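# One-cycles on hypersurfaces beyond Nori's bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** The lines on a very general quintic threefold give non-trivial elements of its Griffiths group, but by a theorem of Clemens they are far from generating it. We prove that on a very general hypersurface of degree $2n-1$ in $\mathbb P^{n+1}$, $n\ge4$, the lines form a basis of the rational Chow group of one-cycles modulo the cycles with trivial Hodge-theoretic invariants. More generally, for every $d\ge\max\{2n-1,n+3\}$ we compute the defect of Nori's connectivity theorem for one-cycles, in the first codimension where it is non-zero and after arbitrary smooth base change.

## § 0. Introduction

Griffiths [Gri] found two kinds of homologically trivial cycles which are not algebraically trivial. Those of the first kind are restrictions of primitive cycles of an ambient variety. This construction was extended by Nori [No] to complete intersections, and by Di Gennaro, Franco and Marini [DGFM] to ambient varieties with isolated singularities. Those of the second kind, such as the difference of two lines on a quintic threefold, do not come from the ambient variety. They are much harder to control: Clemens [Cl] showed that on the very general quintic their Abel–Jacobi invariants span a group of infinite rank.

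Nori's connectivity theorem tells us when cycles of the second kind are invisible in cohomology. Let $X_T\to T$ be a family of smooth hypersurfaces of degree $d$ in $\mathbb P^{n+1}$, whose base is smooth over a subvariety of codimension $c$ in the space of equations. Families of one-cycles have classes in $H^{2n-2}(X_T;\mathbb Q)$, and this group comes from $\mathbb P^{n+1}\times T$ when $c\le d-2n$ (see [V4], and also [Gre3], [Na], [V3]). At $c=d-2n+1$ lines appear. Otwinowska [O] obtained asymptotically optimal bounds in Nori's theorem, constructed cycles in the limit cases, and suggested that cycles should account for the whole defect there. For surfaces, the model is the theorem of Green and Voisin on the largest component of the Noether–Lefschetz locus ([Gre2], [V1]).

Here we prove that for $c=d-2n+1$ the defect is spanned by the lines, in every dimension and every degree $d\ge n+3$ (see Theorems 5 and 7). The main case is $c=0$, that is $d=2n-1$ with $n\ge4$. In this case, to our knowledge, the defect was not known to be bounded independently of $T$. Thus Griffiths' example persists in higher dimension, while Clemens' phenomenon disappears as far as Hodge theory can see. For instance, every curve on a very general septic fourfold has the same invariants as a unique rational combination of its $698005$ lines. We do not prove that cycles with trivial invariants vanish, which is a case of the Bloch–Beilinson conjectures.

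The proof starts from Nori's method, but the Koszul group containing the infinitesimal invariants is now non-zero. We regard an infinitesimal invariant as an algebraic function of the equation of the hypersurface. It satisfies differential equations with constant coefficients, which force its Fourier transform to be supported on binary forms. We then classify the possible Fourier transforms using Hodge modules. The main outside ingredients are Saito's solution of Kollár's conjecture [Sa2] and a formula of Chen and Dirks [CD]. For a $\mathcal D$-module approach to Nori's theorem itself, see [Br].

## § 1. Notation and preliminaries

Let $V$ be a complex vector space of dimension $n+2$, let $P=\mathbb P^{n+1}$ be the space of its one-dimensional subspaces, and let $h$ be the hyperplane class. We always assume
$$n\ge2,\qquad d\ge\max\{2n-1,\ n+3\},$$
and we put $a:=d-n-2\ge1$ and $b:=a+2$. Let $S:=\operatorname{Sym}^dV^\vee$ and $N:=\dim S$, and let $S^\circ\subset S$ be the set of equations of smooth hypersurfaces. The group $\mathcal G:=GL(V)\times\mathbb G_m$ acts on $S$, the second factor by scaling. Cohomology has rational coefficients unless otherwise stated.

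For a smooth variety $T$ over $S^\circ$, let $X_T\subset P\times T$ be the induced family and $\pi:X_T\to T$ the projection. Since $X_T$ has class $dh$, for classes $\alpha_j$ on $T$ we have
$$\pi_*\Big(h^{n-i}\cdot\sum_{j\le n}h^j\alpha_j\Big)=d\,\alpha_i .\tag{1}$$
Hence restriction from $P\times T$ to $X_T$ is injective in degrees $\le 2n+1$. We call the classes in its image *ambient*. The group to be computed is
$$H(T):=H^{2n-2}(X_T)\big/H^{2n-2}(P\times T)=H^{2n-1}(P\times T,X_T).$$

Let $G$ be the Grassmannian of two-dimensional subspaces $U\subset V$. It has dimension $2n$. Put
$$\Phi:=\{(U,f)\in G\times S:\ f|_U=0\}.$$
It is classical that $\Phi$ is generically finite over its image $\Sigma_\ell\subset S$, which has codimension $d-2n+1$ and meets $S^\circ$. For $d\ge2n$ the map $\Phi\to\Sigma_\ell$ is birational, by a dimension count for pairs of lines. For $d=2n-1$ its monodromy group is the full symmetric group [Ha].

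In the dual space $S^\vee=\operatorname{Sym}^dV$ we consider the closed cones
$$C:=\{x^d\}\ \subset\ C':=\{x^{d-1}y\}\ \subset\ B:=\bigcup_{U\in G}\operatorname{Sym}^dU .$$

**Remark 1.** We use Castelnuovo–Mumford regularity as in ([La], 1.8). If two vector bundles on $P$ are $\mu$- and $\mu'$-regular, their tensor product is $(\mu+\mu')$-regular. A $\mu$-regular bundle has a resolution whose $i$-th term is a sum of copies of $\mathcal O(-\mu-i)$.

For a base point free subspace $W\subset S$ put $M_W:=\ker(W\otimes\mathcal O_P\to\mathcal O_P(d))$, and $M:=M_S$. Green [Gre1] proves that $\bigwedge^jM_W$ is $(j+\operatorname{codim}W)$-regular. Moreover there is an exact sequence
$$0\to\textstyle\bigwedge^jM_W\to\bigwedge^jW\otimes\mathcal O\to\bigwedge^{j-1}M_W(d)\to0.$$
It shows that if $\bigwedge^{j-1}M_W$ is $\mu$-regular and $E$ is a $0$-regular bundle, then
$$H^r\big(E\otimes\textstyle\bigwedge^jM_W(t)\big)=0\qquad\text{for } r\ge2,\quad t+r\ge\max\{0,\mu+1-d\}.\tag{2}$$
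Twists are always applied after exterior powers. We put
$$K:=H^1\big(\textstyle\bigwedge^bM(a)\big),\qquad K':=H^1\big(\bigwedge^{b+1}M(a)\big).$$
Each $\xi\in S^\vee$ gives a map $M\to\mathcal O$, and hence a contraction $\iota_\xi:K'\to K$.

**Remark 2.** The complex $\mathcal A_T^\bullet:=\Omega^\bullet_{P\times T}(\log X_T)(-X_T)$ is the kernel of $\Omega^\bullet_{P\times T}\to\Omega^\bullet_{X_T}$, so it computes $H^*(P\times T,X_T;\mathbb C)$. The Hodge filtration is computed by logarithmic complexes on a compactification, whose spectral sequence degenerates at $E_1$ [De]. Restricting these complexes gives a functorial lifting
$$F^uH^k(P\times T,X_T;\mathbb C)\longrightarrow\mathbb H^k(\mathcal A_T^{\ge u})$$
of the inclusion into $\mathbb H^k(\mathcal A^\bullet_T)$. Also, $H^k(P\times T,X_T)$ has weights $\ge k-1$, because both varieties are smooth. These two facts are the basis of [No].

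**Remark 3.** Let $Y$ be an irreducible variety, and let $\mathbb V$ be a non-zero polarizable variation of Hodge structure on a smooth dense open subset. Let $F^u$ be the last non-zero Hodge bundle; then $2u$ is at least the weight of $\mathbb V$. Denote by $\omega_Y(\mathbb V)$ the first non-zero Hodge piece $F_{-u-\dim Y}$ of the right $\mathcal D$-module $IC_Y(\mathbb V)$. It is a torsion-free sheaf on $Y$, generically equal to $\omega_Y\otimes F^u$. Saito ([Sa1], [Sa2]) proved the following.

i) If $\rho:Y'\to Y$ is smooth, then $\omega_{Y'}(\rho^*\mathbb V)=\rho^*\omega_Y(\mathbb V)\otimes\omega_{Y'/Y}$.

ii) If $\rho$ is proper and birational, then $\rho_*\omega_{Y'}(\mathbb V)=\omega_Y(\mathbb V)$. By compactifying, one sees that global sections pull back under any birational morphism.

iii) If $Y$ is projective of dimension $e$, then $H^i(\omega_Y(\mathbb V)\otimes L)=0$ for $i>0$ and $L$ ample. Moreover $H^e(\omega_Y(\mathbb V))=F^{u+e}IH^{2e}(Y,\mathbb V)$, which is the $F^u$ of the monodromy coinvariants of $\mathbb V$.

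If a connected group acts on $Y$ and the local system is equivariant, the Hodge filtration is preserved by the theorem of the fixed part. So the group acts on $H^0(\omega_Y(\mathbb V))$. In particular, for a positive-dimensional cone $Y$ with its scaling action, i) and ii) applied to the blow-up of the vertex give
$$H^0(Y,\omega_Y(\mathbb V))=\bigoplus_{m\ge1}H^0\big(\mathbb P(Y),\omega_{\mathbb P(Y)}(\mathbb V)(m)\big).$$
We call $m$ the *degree* of a section.

**Remark 4.** We identify $\mathcal D_S$-modules with modules over the Weyl algebra. The algebra $A:=\operatorname{Sym}S$ of operators with constant coefficients is the coordinate ring of $S^\vee$. The Fourier transform $\widehat{\mathcal E}$ is the module $\mathcal E$ regarded as a $\mathcal D$-module on $S^\vee$. This is an equivalence of categories which preserves $\mathcal G$-equivariance. Since $\mathcal G$ is connected, submodules of equivariant modules are equivariant. We need two further facts.

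i) ([HK], [Bry].) Let $E$ be a subbundle of the trivial bundle with fibre $S^\vee$ over a smooth projective variety. Up to shift, the Fourier transform exchanges the direct image of $\mathcal O_E$ on $S^\vee$ with that of $\mathcal O_{E^\perp}$ on $S$. Hence, if $Y$ is the image of $E$, the Decomposition Theorem shows that the transform of $IC_Y(\mathbb C)$ is a summand of a cohomology module of the direct image of $\mathcal O_{E^\perp}$.

ii) ([CD], Theorem 1.4.) Let $\mathcal E$ be the left $\mathcal D$-module of a $\mathbb G_m$-equivariant pure Hodge module of weight $\nu$ on $S$. Denote by $\mathcal E^\chi$, $\chi\in\mathbb Z$, the subspace where the Euler field acts by $\chi-N$. Then $\widehat{\mathcal E}$ underlies a pure Hodge module of weight $\nu-N$, and
$$F_p\,\widehat{\mathcal E}^{\,N-\chi}=F_{p-\chi}\,\mathcal E^\chi .$$

## § 2. Generation by lines

**Theorem 5.** *Let $n\ge2$ and $d\ge\max\{2n-1,n+3\}$. Let $\Sigma\subset S^\circ$ be a smooth irreducible locally closed subvariety of codimension $c\le d-2n+1$, and let $T\to\Sigma$ be a smooth morphism with $T$ irreducible. Assume that the scheme of lines $\Phi_T:=\Phi\times_ST$ is étale over $T$ (it may be empty). Let $L_1,\dots,L_r\subset X_T$ be the families of lines given by its connected components. Then*

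**a)** *$H^{2n-2}(X_T)$ is spanned by the ambient classes and $[L_1],\dots,[L_r]$;*

**b)** *if $d=2n-1$, the only relation among the $[L_i]$ in $H(T)$ is $\sum[L_i]=0$; if $d\ge2n$, then $r\le1$ and there is no relation.*

**Remark 6.** i) The hypothesis on $\Phi_T$ always holds after shrinking $\Sigma$. No condition is placed on the degree or the relative dimension of $T\to\Sigma$.

ii) The hypothesis $d\ge n+3$ cannot be dropped. The cases with $d=n+2\ge2n-1$ are quartic surfaces and quintic threefolds. Statement a) fails for the former, which have infinitely many Noether–Lefschetz divisors, and for the latter by [Cl].

*Proof of Theorem 5.* Steps 1 to 4 attach to $H(T)$ a $\mathcal D$-module whose Fourier transform is supported on $B$. Steps 5 and 6 give opposite bounds for the degrees of the sections of this transform. Comparing them proves a) in Step 7. Part b) is Step 8.

Call $T$ a *chart* if it is affine and we are given a smooth morphism $T^+\to S$ with $T=T^+\times_S\overline\Sigma$. Smooth morphisms lift locally, so any $T$ is covered by charts. Affine open subsets of charts are charts.

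On a chart let $\mathcal M:=\mathcal H^c_T(\mathcal O_{T^+})$ be the local cohomology $\mathcal D$-module; for $c=0$ it is just $\mathcal O_T$. Filtering by the order of the pole gives locally free $\mathcal O_T$-modules as quotients. So $\mathcal M$ has no higher cohomology, and a non-zero section of $\mathcal M$ has support equal to $T$.

***Step 1.*** *We have $H^k(P\times T,X_T)=0$ for $k\le2n-2$. The Hodge structure $H(T)$ is of type $(n-1,n-1)$, and it vanishes if $c<d-2n+1$.*

*If $c=d-2n+1$ and $T$ is a chart, there is an injection*
$$H(T)_{\mathbb C}\longrightarrow\operatorname{Hom}(K,H^0(\mathcal M)),\qquad\eta\mapsto\delta_\eta,$$
*compatible with morphisms of charts over $S$. The values of $\delta_\eta$ are killed by the vector fields tangent to the fibres of $T^+\to S$. If $T^+\to S$ is étale, and $(\xi_\alpha)$, $(\partial_\alpha)$ are dual bases of $S^\vee$ and $S$, then*
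$$\sum_\alpha\partial_\alpha\,\delta_\eta(\iota_{\xi_\alpha}\kappa')=0\qquad\text{for all }\kappa'\in K'.\tag{3}$$

*Proof of Step 1.* Suppose first that $T$ is a chart, with local equations $t_1,\dots,t_c$ in $T^+$. Multiplication by $\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_c}{t_c}$ defines the Gysin quasi-isomorphisms for the smooth pairs $P\times T\subset P\times T^+$ and $X_T\subset X_{T^+}$. Taking kernels gives a quasi-isomorphism
$$\mathcal A_T^\bullet\longrightarrow\mathcal B^{\bullet+c},\qquad\mathcal B^q:=\mathcal A^q_{T^+}\otimes\mathcal M .$$
By Remark 2, $F^uH^k(P\times T,X_T;\mathbb C)$ therefore injects into $\mathbb H^{k+c}(\mathcal B^{\ge u+c})$.

On $P\times T^+$, let $\mathcal N$ be the bundle of vector fields along $T^+$ which kill the universal equation $f$, regarded as a section of $\mathcal O_P(d)$. It is an extension of $M$ by $T_{T^+/S}$. The quotient of $T_{P\times T^+}(-\log X_{T^+})$ by $\mathcal N$ is an extension of $T_P$ by $\mathcal O$. Hence $\mathcal B^q$ has a filtration with quotients
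$$\big(\Omega^i_P\otimes\textstyle\bigwedge^jM^\vee(-d)\big)\boxtimes\big(\Omega^l_{T^+/S}\otimes\mathcal M\big),\qquad i+j+l\in\{q-1,q\}.$$
The $H^s$ of the first factor is dual to $H^{n+1-s}(\bigwedge^iT_P\otimes\bigwedge^jM(a))$. For $s=n$ this vanishes when $j<b$, by regularity. For $s<n$ it vanishes when $j\le d$, by (2). Thus
$$H^s(\mathcal B^q)=0\qquad\text{if } s<n,\ q\le d,\qquad\text{or if } s=n,\ q<b.$$

Let $k\le2n-1$, so that $k+c\le d$. The first vanishing gives $F^{k-n+1}H^k(P\times T,X_T;\mathbb C)=0$. So the weights of this group lie between $k-1$ and $2k-2n$. It is therefore zero for $k\le2n-2$, and of type $(n-1,n-1)$ for $k=2n-1$. Furthermore $H(T)_{\mathbb C}$ injects into the kernel of the differential
$$H^n(\mathcal B^{n-1+c})\to H^n(\mathcal B^{n+c}).$$
The source vanishes if $n-1+c<b$, that is, if $c<d-2n+1$.

Now let $n-1+c=b$. Restrict forms to the leaves of the foliation $\mathcal N$. Since $\mathcal N$ kills $f$, this gives a map of complexes from $\mathcal B^\bullet$ to the de Rham complex along the leaves,
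$$\mathcal C^\bullet:=\textstyle\bigwedge^\bullet\mathcal N^\vee(-d)\otimes\mathcal M.$$
In degree $b$ its kernel only involves quotients with $j<b$. Hence
$$H^n(\mathcal B^b)\hookrightarrow H^n(\mathcal C^b)=H^n\big(\textstyle\bigwedge^bM^\vee(-d)\big)\otimes H^0(\mathcal M)=K^\vee\otimes H^0(\mathcal M).$$
This defines $\delta_\eta$, which is killed by the differential of $\mathcal C^\bullet$.

Locally $T^+$ is étale over a product of $S$ with an affine space, and then $\mathcal N=M\oplus T_{T^+/S}$. The differential of $\delta_\eta$ has two components. One is its relative differential, in $K^\vee\otimes H^0(\Omega^1_{T^+/S}\otimes\mathcal M)$. The other is $\sum\xi_\alpha\wedge\partial_\alpha\delta_\eta$, in $K'^\vee\otimes H^0(\mathcal M)$. Their vanishing gives the last two assertions.

For general $T$, take a finite cover by charts $T_i$. The Mayer–Vietoris spectral sequence gives the vanishing for $k\le2n-2$ and an injection $H(T)\hookrightarrow\bigoplus H(T_i)$. $\square$

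***Step 2.*** *It suffices to prove the theorem under the following assumptions: $c=d-2n+1$; $\overline\Sigma$ is $\mathcal G$-invariant; $\Sigma$ is the intersection of $\overline\Sigma$ with an affine open subset of $S$; $T\to\Sigma$ is a finite étale Galois cover; and $\Phi_T$ is a disjoint union of copies of $T$.*

*Proof of Step 2.* Passing to a Galois cover of $T$ and taking invariants, we may assume that $\Phi_T$ is split. If $\Phi_T$ is non-empty, then $\overline\Sigma=\Sigma_\ell$. In particular, for $c<d-2n+1$ it is empty and Step 1 proves the theorem. So let $c=d-2n+1$.

Restriction from $H(T)$ to any dense open subset is injective. Indeed, by Step 1 this can be checked on charts, where it holds for sections of $\mathcal M$.

Suppose that $\overline\Sigma$ is not invariant, so that $\Phi_T$ is empty. By generic smoothness there is a dense open $T'\subset T$ such that $\mathcal G\times T'$ is smooth over a smooth subvariety of $S^\circ$ of codimension $<c$. The family over $\mathcal G\times T'$ is isomorphic to $\mathcal G\times X_{T'}$. Hence
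$$H(T)\subset H(T')\subset H(\mathcal G\times T')=0,$$
and we are done.

Suppose that $\overline\Sigma$ is invariant. It is enough to find $T'\to T$ of the required kind with $H(T)\to H(T')$ injective. Shrink $T$ to a chart, and choose a slice $T_0^+\subset T^+$ which is étale over $S$ and passes through a point of $T$. Put $T_0:=T_0^+\cap T$, shrunk so as to be affine and irreducible. By Step 1, $\delta_\eta$ is analytically locally a pull-back from $S$. So it remains non-zero on the slice if $\eta\ne0$, and $H(T)\hookrightarrow H(T_0)$. Finally shrink $\Sigma$ and take the Galois closure of $T_0$. Both operations are injective on $H$. $\square$

From now on we make the assumptions of Step 2, and we denote by $\Gamma$ the Galois group of $T\to\Sigma$.

***Step 3.*** *If $\xi\in S^\vee\setminus B$, then $\iota_\xi:K'\to K$ is surjective.*

*Proof of Step 3.* Put $S':=\operatorname{Sym}^{d-1}V^\vee$, and define $\gamma:S'\to V$ by $\langle\gamma(g),x\rangle=\xi(gx)$. Its image $E$ is the smallest subspace of $V$ with $\xi\in\operatorname{Sym}^dE$, so $\dim E\ge3$. Consequently the contractions
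$$E\otimes\textstyle\bigwedge^2V^\vee\to V^\vee,\qquad E\otimes\bigwedge^3V^\vee\to\bigwedge^2V^\vee\tag{4}$$
are surjective. The hyperplane $\ker\xi$ is base point free, and $Q:=M_{\ker\xi}$ is the kernel of the surjection $\xi:M\to\mathcal O$.

We claim that *$Q$ is $2$-regular, and $\bigwedge^jQ$ is $j$-regular for $j\ge2$*. This improves Green's bound by one for $j\ge2$. By Remark 1 we already have
$$H^r\big(\textstyle\bigwedge^jQ(t)\big)=0\qquad\text{for } j\ge1,\ r\ge2,\ t+r\ge j-1,\tag{5}$$
so only $H^1$ needs attention.

*The case $j=1$.* By the Koszul complex, $H^0(M(1))$ is spanned by the elements $z(g,x\wedge y):=gx\otimes y-gy\otimes x$ with $g\in S'$. We have $\xi(z(g,x\wedge y))=\gamma(g)\lrcorner(x\wedge y)$. By (4), $H^0(M(1))\to V^\vee$ is onto, so $H^1(Q(1))=0$.

Similarly, let $\omega=x_1\wedge x_2\wedge x_3$. The section $\sum_\sigma\pm gx_{\sigma1}\otimes x_{\sigma2}\otimes x_{\sigma3}$ of $M\otimes\Omega^1_P(2)$ maps to $\gamma(g)\lrcorner\omega$ in $H^0(\Omega^1_P(2))=\bigwedge^2V^\vee$. Since $M\otimes\Omega_P^1$ is $3$-regular, (4) gives $H^1(Q\otimes\Omega^1_P(2))=0$. By the Euler sequence, $H^0(Q(1))\otimes V^\vee\to H^0(Q(2))$ is onto. As $Q$ is $2$-regular, we obtain an exact sequence
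$$0\to Q'\to H^0(Q(1))\otimes\mathcal O\to Q(1)\to0\tag{6}$$
in which $Q'$ is $2$-regular.

*The case $j=2$.* The group $H^1(\bigwedge^2Q(1))$ is the cokernel of $\iota_\xi:H^0(\bigwedge^2M(1))\to H^0(Q(1))$. For $g,g'\in S'$, this map sends the section $\sum_\sigma\pm(gx_{\sigma1}\wedge g'x_{\sigma2})\otimes x_{\sigma3}$ to
$$z(g',\gamma(g)\lrcorner\omega)+z(g,\gamma(g')\lrcorner\omega).$$
So it suffices to show that the following complex of contractions is exact in the middle:
$$\operatorname{Sym}^2S'\otimes\textstyle\bigwedge^3V^\vee\to S'\otimes\bigwedge^2V^\vee\to V^\vee .$$
Write $S'\cong\ker\gamma\oplus E$. By (4), the summand $\ker\gamma\otimes\bigwedge^2V^\vee$ lies in the image. The complex with $E$ in place of $S'$ is dual to
$$V\to E^\vee\otimes\textstyle\bigwedge^2V\to\operatorname{Sym}^2E^\vee\otimes\bigwedge^3V.$$
This is part of the Koszul complex of the variables of $\operatorname{Sym}E^\vee$, tensored with $\bigwedge^\bullet(V/E)$. That complex is exact in positive polynomial degree, as required.

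*The case $j\ge3$.* Put $\mathcal F:=\bigwedge^{j-1}Q(j-2)$. By induction $H^1(\mathcal F)=0$, and by (5) $H^r(\mathcal F(-r))=0$ for $r\ge2$. The linear resolution of $Q'$ then gives $H^2(\mathcal F\otimes Q')=0$, and (6) gives $H^1(\mathcal F\otimes Q(1))=0$. Since $\bigwedge^jQ(j-1)$ is a direct summand of $\mathcal F\otimes Q(1)$, the claim follows.

Now $\iota_\xi$ factors as
$$H^1\big(\textstyle\bigwedge^{b+1}M(a)\big)\to H^1\big(\bigwedge^bQ(a)\big)\to H^1\big(\bigwedge^bM(a)\big).$$
The cokernel of the first map injects into $H^2(\bigwedge^{b+1}Q(a))$, which vanishes by (5). The cokernel of the second injects into $H^1(\bigwedge^{a+1}Q(a))$, which vanishes by the claim because $a\ge1$. $\square$

Let $\mathbb U$ be the local system on $\Sigma$ defined by the representation $H(T)$ of $\Gamma$, regarded as a variation of type $(0,0)$. Let $\mathcal E$ be the left $\mathcal D_S$-module of the pure Hodge module $IC_{\overline\Sigma}(\mathbb U)$.

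***Step 4.*** *The module $\mathcal E$ is $\mathcal G$-equivariant, and $\widehat{\mathcal E}$ is supported on $B$.*

*Proof of Step 4.* Étale algebras lift along surjections of rings, so $T$ is a chart with $T^+\to S$ étale. The Weyl algebra module $H^0(\mathcal M)$ is the direct image of $\mathcal O_T$ on $S$. It is unchanged if $T^+$ is replaced by an étale neighbourhood of $T$, and each element of $\Gamma$ extends to a map from such a neighbourhood to $T^+$. So $\eta\mapsto\delta_\eta$ is $\Gamma$-equivariant.

Let $\rho\subset H(T)_{\mathbb C}$ be an irreducible subrepresentation. We obtain a non-zero map
$$\delta:K\to\operatorname{Hom}_\Gamma(\rho,H^0(\mathcal M)).$$
The target is the direct image on $S$ of the flat bundle on $\Sigma$ attached to $\rho^\vee$. Its unique simple submodule is $IC_{\overline\Sigma}(\rho^\vee)$, which is therefore contained in $\mathcal D_S\cdot\delta(K)$. The rational representation $H(T)$ is self-dual, so every simple summand of $\mathcal E$ arises in this way. It remains to prove both assertions for $\mathcal D_S\cdot\delta(K)$.

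By (3), the $A$-module $A\cdot\delta(K)$ is a quotient of the cokernel of the map $K'\otimes A\to K\otimes A$ whose value at $\xi\in S^\vee$ is $\iota_\xi$. By Step 3 it is killed by a power of the ideal of $B$. The elements killed by some power of a given ideal of $A$ form a $\mathcal D$-submodule. This proves the assertion on the support.

For the equivariance, consider the chart $\mathcal G\times T\subset\mathcal G\times T^+$, mapped to $S$ by the action. A class $\eta$ extends to it through the isomorphism $X_{\mathcal G\times T}\cong\mathcal G\times X_T$. Restricting to the slices $\{g\}\times T^+$ shows that the invariant of the extension is $g\cdot\delta_\eta$, for the natural action of $\mathcal G$ on $K^\vee$. By Step 1 this invariant is killed by the vector fields along the fibres of $\mathcal G\times T^+\to S$. At $g=1$ this says that $\delta_\eta$ intertwines the action of $\operatorname{Lie}\mathcal G$ on $K$ with its action on $H^0(\mathcal M)$ by vector fields.

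Thus, as a $\operatorname{Lie}\mathcal G$-module, $\mathcal D_S\cdot\delta(K)$ is a quotient of the rational $\mathcal G$-module $\mathcal D_S\otimes K$. So it is equivariant. $\square$

By Remark 4, $\widehat{\mathcal E}$ underlies a pure Hodge module of weight $-c$. It is a direct sum of simple Hodge modules $IC_Y(\mathbb V)$, where $Y\subset B$ is an irreducible $\mathcal G$-invariant cone and $\mathbb V$ is a simple equivariant variation. Fix one such summand with $Y\neq\{0\}$.

***Step 5.*** *Every non-zero section of $\omega_Y(\mathbb V)$ of degree $m$ satisfies $2m\ge\dim Y+c$.*

*Proof of Step 5.* The variation $\mathbb V$ has weight $-c-\dim Y$. So, with $u$ as in Remark 3, we have $2u\ge-c-\dim Y$. Divide the section by the volume form of $S^\vee$, which has degree $N$. This gives a non-zero element of
$$F_{N-u-\dim Y}\,\widehat{\mathcal E}^{\,m}=F_{m-u-\dim Y}\,\mathcal E^{N-m}.$$
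Since $\mathbb U$ has type $(0,0)$ and $\Sigma$ has codimension $c$, the Hodge filtration of the left module $\mathcal E$ starts at $F_c$. Hence
$$m\ge u+\dim Y+c\ge(\dim Y+c)/2.\qquad\square$$

***Step 6.*** *Assume $Y\not\subset C'$, and put $w:=\dim Y-2n$. Then either $Y=B$ and $\mathbb V$ is constant, or $\omega_Y(\mathbb V)$ has a non-zero section of degree $m$ with $2m\le w+d$.*

*Proof of Step 6.* A point of $B\setminus C$ lies in $\operatorname{Sym}^dU$ for a unique $U$. Fix $U$, and let $Y_0$ be the closure of $(Y\setminus C)\cap\operatorname{Sym}^dU$. The stabilizer of $U$ is connected, so $Y_0$ is an irreducible $GL(U)$-invariant cone, of dimension $w\le d+1$. The homogeneous bundle over $G$ with fibre $Y_0$ maps properly and birationally onto $Y$.

Let $\mathbb V_0$ be the restriction of $\mathbb V$ to $Y_0$, and write
$$H^0(Y_0,\omega_{Y_0}(\mathbb V_0))=\bigoplus_{m\ge1}R_m .$$
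The kernel of the map from the stabilizer of $U$ to $GL(U)$ is connected and acts trivially on $Y_0$. Hence it acts trivially on $\mathbb V_0$. So $R_m$ is a sum of irreducible representations $\mathbb S_\lambda U^\vee$ of $GL(U)$, with $\lambda_1\ge\lambda_2$ and $\lambda_1+\lambda_2=md$.

By Remark 3, the sections of degree $m$ of $\omega_Y(\mathbb V)$ are the sections on $G$ of $\omega_G$ tensored with the homogeneous bundle defined by $R_m$. Since $\omega_G=\mathcal O_G(-n-2)$, the Borel–Weil theorem gives:

(★) *if $R_m$ contains $\mathbb S_\lambda U^\vee$ with $\lambda_2\ge n+2$, then $\omega_Y(\mathbb V)$ has a non-zero section of degree $m$.*

Let $m_0$ be the least integer with $R_{m_0}\ne0$. We prove three facts.

*i) Either $m_0\le w-1$, or $Y=B$ and $\mathbb V$ is constant.*

Put $e:=w-1=\dim\mathbb P(Y_0)$ and $\mathcal F:=\omega_{\mathbb P(Y_0)}(\mathbb V_0)$. If $m_0>e$, then $\mathcal F(1),\dots,\mathcal F(e)$ have no cohomology, by Remark 3, iii). The direct image of $\mathcal F$ under a finite linear projection to $\mathbb P^e$ is then a sum of copies of $\mathcal O(-e-1)$ ([ES], Proposition 2.1). Thus
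$$h^e(\mathcal F)=\operatorname{rank}\mathcal F\cdot\deg\mathbb P(Y_0).$$
But $H^e(\mathcal F)$ is the $F^u$ of the coinvariants of $\mathbb V_0$, so its dimension is at most $\operatorname{rank}\mathcal F$. It follows that $Y_0$ is linear, hence equal to $\operatorname{Sym}^dU$, and that $\mathbb V_0$ has a non-zero constant part. Since $G$ is simply connected, $\mathbb V$ has one too. Being simple, $\mathbb V$ is constant.

*ii) Every $\mathbb S_\lambda U^\vee\subset R_{m_0}$ has $\lambda_2\ge m_0-1$.*

Let $y_0,\dots,y_d$ be coordinates on $\operatorname{Sym}^dU$, with $y_i$ of weight $(d-i,i)$. Let $\tau$ be the one-parameter subgroup of $GL(U)$ with $\tau(t)^*y_i=t^iy_i$. A highest weight vector $s\in\mathbb S_\lambda U^\vee$ satisfies $\tau(t)^*s=t^{\lambda_2}s$.

Put $Y_1:=Y_0\cap\{y_0=1\}$. Scaling identifies $Y_0\cap\{y_0\ne0\}$ with $\mathbb G_m\times Y_1$. On this open set $s=t^{m_0-1}dt\wedge s_1$, where $s_1$ is a section of $\omega_{Y_1}(\mathbb V_0)$ with $\tau(t)^*s_1=t^{\lambda_2}s_1$. The automorphism $(t,y)\mapsto(t,\tau(t)y)$ of $\mathbb G_m\times Y_1$ extends to a birational morphism
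$$\psi:Y_0\to\mathbb A^1\times Y_1,\qquad(y_0,\dots,y_d)\mapsto\big(y_0;\ (1,\,y_1,\,y_0y_2,\,\dots,\,y_0^{d-1}y_d)\big).$$
By equivariance, $\psi$ identifies the variations on the two sides. By Remark 3, ii),
$$\psi^*(dt\wedge s_1)=t^{\lambda_2}dt\wedge s_1$$
is a section of $\omega_{Y_0}(\mathbb V_0)$ on all of $Y_0$. It has degree $\lambda_2+1$, so $\lambda_2+1\ge m_0$.

*iii) If $\mathbb S_\lambda U^\vee\subset R_m$ and $\lambda_1-\lambda_2\ge3$, then $R_{m+1}$ contains some $\mathbb S_{\lambda'}U^\vee$ with $\lambda'_2\ge\lambda_2+2$.*

Evaluate $\mathbb S_\lambda U^\vee$ at a general point $\xi\in Y_0$, and apply a general linear form on the fibre of the sheaf. This gives a non-zero element $\sigma$ of the dual of $\mathbb S_\lambda U^\vee$, that is, a binary form of degree $\lambda_1-\lambda_2$. The multiplication
$$\mathbb S_\lambda U^\vee\otimes\operatorname{Sym}^dU^\vee=\bigoplus_i\mathbb S_{(\lambda_1+d-i,\ \lambda_2+i)}U^\vee\longrightarrow R_{m+1},$$
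followed by the same evaluation, is $\sigma\otimes\xi$.

Suppose that all the summands with $i\ge2$ map to zero. Then $\sigma\otimes\xi$ lies in the components with $i\le1$. So it is killed by the square of Cayley's operator, whose target only has components with $i\ge2$. With subscripts denoting partial derivatives, this reads
$$\sigma_{11}\otimes\xi_{22}-2\,\sigma_{12}\otimes\xi_{12}+\sigma_{22}\otimes\xi_{11}=0 .$$
Hence the spans of the second derivatives of $\sigma$ and of $\xi$ have dimensions adding up to at most $3$. For a binary form of degree $\ge3$, this span is one-dimensional only if the form is a power of a linear form. As $\xi\notin C$, we may choose coordinates in which $\sigma$ is a power of the first variable. Then $\xi_{22}=0$, so $\xi\in C'$, a contradiction. This proves iii).

We deduce by induction that for every $m\ge m_0$ there is $\mathbb S_\lambda U^\vee\subset R_m$ with
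$$\lambda_2\ge\min\{n+2,\ 2m-m_0-1\}.$$
The case $m=m_0$ is ii). When $\lambda_1-\lambda_2\ge3$, the passage from $m$ to $m+1$ is iii). Otherwise $\lambda_2\ge(md-2)/2$, and multiplying a highest weight vector by $y_0$ gives the same $\lambda_2$ in $R_{m+1}$. This suffices: for $m\ge2$ we have $\lambda_2\ge d-1\ge n+2$, and for $m=m_0=1$ we have $\lambda_2\ge2$.

So (★) applies with $m:=\max\{m_0,\lceil(n+3+m_0)/2\rceil\}$. If $m_0\le w-1$, then
$$2m\le\max\{2w-2,\ n+3+w\}\le w+d,$$
because $w\le d+1$ and $d\ge n+3$. Together with i), this proves the step. $\square$

***Step 7.*** *The classes $[L_i]$ span $H(T)$.*

*Proof of Step 7.* We go through the possible summands $IC_Y(\mathbb V)$ of $\widehat{\mathcal E}$. The orbits $C\setminus\{0\}$ and $C'\setminus C$ have connected stabilizers in $\mathcal G$, so $\mathbb V$ is constant if $Y\subset C'$.

- $Y=C$ is impossible. Since $H^0(P,\omega_P(d))\neq0$, there would be a section of degree $1$, contrary to Step 5.
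- $Y=C'$ is impossible. Apply Remark 4, i) to the bundle over $P$ with fibre $x^{d-1}V$, whose annihilator consists of the forms singular at $x$. The corresponding summand of $\mathcal E$ would be supported on $S\setminus S^\circ$, whereas its support is $\overline\Sigma$.
- If $Y\not\subset C'$, Step 5 gives $2m\ge(2n+w)+(d-2n+1)=w+d+1$ for every non-zero section. By Step 6, $Y=B$ and $\mathbb V$ is constant. Apply Remark 4, i) to the bundle over $G$ with fibre $\operatorname{Sym}^dU$, whose annihilator is $\Phi$. The corresponding simple summands of $\mathcal E$ occur in the direct image of $\mathcal O_\Phi$.
- If $Y=\{0\}$, the corresponding simple summands of $\mathcal E$ are copies of $\mathcal O_S$. Then $c=0$, and again they occur in the direct image of $\mathcal O_\Phi$.

So either $H(T)=0$, or $\overline\Sigma=\Sigma_\ell$ and every irreducible constituent of $H(T)_{\mathbb C}$ occurs in the permutation representation of $\Gamma$ on the lines. This action is transitive, because $\Phi$ is irreducible. Let $\Gamma_1$ be the stabilizer of $L_1$. By Frobenius reciprocity, $H(T)$ is generated as a $\Gamma$-module by
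$$H(T)^{\Gamma_1}=H(T_1),\qquad T_1:=T/\Gamma_1.$$
Here $T_1$ is an open subset of $\Phi$. It remains to show that $H(T_1)$ is spanned by the class of the tautological line $L\subset X_{T_1}$.

By Step 1, any element of $H(T_1)$ lifts to a class $\alpha\in H^{2n-2}(X_{T_1})$ of lowest weight $2n-2$. The variety $X_{T_1}\setminus L$ is open in a vector bundle over the open subset $\{(x,U):x\not\subset U\}$ of $P\times G$. On an open subset of a smooth variety, classes of lowest weight extend to the whole variety [De]. So on $X_{T_1}\setminus L$ the class $\alpha$ is a pull-back from $P\times G$, and hence from $P\times T_1$. Thus $\alpha$ differs from an ambient class by a class supported on $L$. As $L$ is irreducible of codimension $n-1$, this difference is a multiple of $[L]$. $\square$

The last step is a standard infinitesimal computation, in the manner of [V2].

***Step 8.*** *The relations among the $[L_i]$ are those stated in* b).

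*Proof of Step 8.* We first show that the class of $L=L_1$ is not ambient. Fix a fibre $X$ of $X_T$, with its line $\ell$. Let $W\subset S$ be the corresponding tangent space to $\Sigma$. It has codimension $c$. It is base point free, because it contains the tangent space to the orbit, which is the part of degree $d$ of the Jacobian ideal.

The bundle $M_W|_X\subset T_{X_T}|_X$ is the tangent bundle to the fibres of $X_T\to P$. The map $L\to P$ is smooth, because the universal line over $\Phi$ is homogeneous over $P$. Hence $M_W|_\ell$ surjects onto the normal bundle $N_{L/X_T}|_\ell=N_{\ell/X}$, which has rank $n-1$.

Consider the image of $[L]$ under
$$F^{n-1}H^{2n-2}(X_T;\mathbb C)\to H^{n-1}(X_T,\Omega^{n-1}_{X_T})\to H^{n-1}\big(X,\textstyle\bigwedge^{n-1}M_W^\vee\big).$$
If $[L]$ were ambient, by strictness it would come from $F^{n-1}H^{2n-2}(P\times T;\mathbb C)$. Its image would then factor through $H^{n-1}(P,\bigwedge^{n-1}W^\vee\otimes\mathcal O_P)=0$.

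On the other hand $\omega_X=\mathcal O_X(a)$, and by Serre duality the image of the cycle class is the functional
$$H^1\big(X,\textstyle\bigwedge^{n-1}M_W(a)\big)\to H^1\big(\ell,\bigwedge^{n-1}M_W(a)\big)\to H^1(\ell,\det N_{\ell/X}\otimes\omega_X)=\mathbb C .$$
The second map is onto because $\ell$ is a curve. As for the first, $\bigwedge^{n-2}M_W$ is $(a+1)$-regular by Green's bound, so (2) gives
$$H^{1+i}\big(P,\textstyle\bigwedge^{n-1}M_W(a-i)\big)=0\qquad\text{for } i\ge1.$$
By the Koszul resolution of $\ell$, restriction from $P$ to $\ell$ is already onto on $H^1$. The functional is therefore non-zero, and $[L]\ne0$ in $H(T)$. This proves b) for $d\ge2n$.

Let $d=2n-1$. The cycle $\sum L_i$ comes from the universal hypersurface over $S$, which is a vector bundle over $P$. So its class is ambient. The monodromy group is the full symmetric group, hence $\bigoplus\mathbb QL_i/\mathbb Q\sum L_i$ is an irreducible $\Gamma$-module. Its map to $H(T)$ is non-zero, hence injective. This completes the proof of Theorem 5. $\square$

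We now pass to the cycles on a single hypersurface $X=\{f=0\}$, with $f\in S^\circ$. Fix a countable algebraically closed subfield $k\subset\mathbb C$. Let $T$ run over the spectra of the smooth finitely generated $k$-subalgebras of $\mathbb C$ containing the coefficients of $f$. Spreading out cycles gives a class map to the Deligne–Beilinson cohomology of the complexified families,
$$CH_1(X)_{\mathbb Q}=\varinjlim CH^{n-1}(X_T)_{\mathbb Q}\longrightarrow\varinjlim H^{2n-2}_{\mathcal D}\big(X_{T,\mathbb C},\mathbb Q(n-1)\big).$$
Denote its kernel by $I(X)$. The homology class, the rational Abel–Jacobi invariant and the higher Abel–Jacobi invariants of [Le] all vanish on $I(X)$.

**Theorem 7.** *Let $n\ge2$ and $d\ge\max\{2n-1,n+3\}$. Assume that the coefficients of $f$ generate a field of transcendence degree at least $N-(d-2n+1)$ over $k$. Then*

**a)** *if $d=2n-1$, the lines of $X$ form a basis of $CH_1(X)_{\mathbb Q}/I(X)$;*

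**b)** *if $d\ge2n$, then $X$ contains at most one line, and a basis is given by $h^{n-1}$ together with this line, if there is one;*

**c)** *$I(X)$ contains the algebraically trivial cycles.*

**Remark 8.** i) Let $X$ be very general of degree $2n-1$, with $n\ge4$, and let $r$ be the number of its lines. The theorem gives a direct sum decomposition
$$\operatorname{Griff}_1(X)_{\mathbb Q}=\mathbb Q^{\,r-1}\oplus\big(I(X)/\text{algebraic equivalence}\big),$$
whose first summand is spanned by the differences of lines. Take $k=\overline{\mathbb Q}$. The Hodge conjecture, together with the Bloch–Beilinson conjecture on the injectivity of rational Abel–Jacobi maps over $\overline{\mathbb Q}$, predicts $I(X)=0$ (see [Le]). If so, the lines are a basis of $CH_1(X)_{\mathbb Q}$ itself.

ii) Let $n=3$ and $d\ge6$. Consider an irreducible family of smooth threefolds of degree $d$ in $\mathbb P^4$, of codimension at most $d-5$. By b), the Abel–Jacobi map of its very general member has torsion image, unless the family is dense in the locus of threefolds containing a line.

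*Proof of Theorem 7.* The $k$-Zariski closure of $f$ in $S$ has codimension at most $d-2n+1$. If $X$ contains a line, this closure is $\Sigma_\ell$; for $d\ge2n$ the line is then unique. By generic smoothness, Theorem 5 applies to a cofinal system of bases $T$, over which we may assume that all the lines of $X$ are defined.

We claim that a cycle $Z$ lies in $I(X)$ if and only if it has degree zero and its class in $H(T)$ vanishes for some such $T$. The conditions are clearly necessary.

Conversely, assume that they hold. For $i<n-1$ the cycle $\pi_*(h^{n-i}\cdot Z)$ has positive codimension in $T$, so it vanishes after shrinking $T$. For $i=n-1$ it vanishes because $\deg Z=0$. The Betti class of $Z$ is ambient, so it is zero by (1). Hence the Deligne–Beilinson class of $Z$ comes from $H^{2n-3}(X_T;\mathbb C)$. By Step 1 this group equals $H^{2n-3}(P\times T;\mathbb C)$, so the Deligne–Beilinson class is ambient too. Formula (1) also holds in Deligne–Beilinson cohomology, and shows that this class is zero. The claim follows.

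By the claim and Theorem 5, the degree and the class in $H(T)$ identify $CH_1(X)_{\mathbb Q}/I(X)$ with $\mathbb Q\oplus H(T)$. This gives b). It also gives a), since the sum of the lines has non-zero degree and vanishes in $H(T)$.

Finally, let $Z=\mathcal Z_p-\mathcal Z_q$, where $\mathcal Z$ is a family of one-cycles on $X$ parametrized by a smooth connected projective curve. Spread this curve out to a smooth family $T'\to T$ with connected fibres and two sections $p$ and $q$. Theorem 5 applies to $T'$. So the class of $\mathcal Z$ in $H(T')$ is a combination of lines, and hence a pull-back from $H(T)$. Its restrictions along $p$ and $q$ therefore agree. Thus $Z$ has degree zero and vanishes in $H(T)$, and the claim gives c). $\square$

## References

[Br] D. Brogan, *Nori's connectivity theorem from the perspective of D-modules*, arXiv:2209.13683.

[Bry] J.-L. Brylinski, *Transformations canoniques, dualité projective, théorie de Lefschetz, transformations de Fourier et sommes trigonométriques*, Astérisque 140–141 (1986).

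[CD] Q. Chen, B. Dirks, *On V-filtration, Hodge filtration and Fourier transform*, Selecta Math. 29 (2023); arXiv:2111.04622.

[Cl] H. Clemens, *Homological equivalence, modulo algebraic equivalence, is not finitely generated*, Publ. Math. IHÉS 58 (1983).

[De] P. Deligne, *Théorie de Hodge II, III*, Publ. Math. IHÉS 40 (1971) and 44 (1974).

[DGFM] V. Di Gennaro, D. Franco, G. Marini, *A Griffiths' Theorem for varieties with isolated singularities*, arXiv:1007.0891.

[ES] D. Eisenbud, F.-O. Schreyer, *Resultants and Chow forms via exterior syzygies*, J. Amer. Math. Soc. 16 (2003).

[Gre1] M. Green, *A new proof of the explicit Noether–Lefschetz theorem*, J. Differential Geom. 27 (1988).

[Gre2] M. Green, *Components of maximal dimension in the Noether–Lefschetz locus*, J. Differential Geom. 29 (1989).

[Gre3] M. Green, *Griffiths' infinitesimal invariant and the Abel–Jacobi map*, J. Differential Geom. 29 (1989).

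[Gri] P. Griffiths, *On the periods of certain rational integrals I, II*, Ann. of Math. 90 (1969).

[Ha] J. Harris, *Galois groups of enumerative problems*, Duke Math. J. 46 (1979).

[HK] R. Hotta, M. Kashiwara, *The invariant holonomic system on a semisimple Lie algebra*, Invent. Math. 75 (1984).

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[Le] J. D. Lewis, *A filtration on the Chow groups of a complex projective variety*, Compositio Math. 128 (2001).

[Na] J. Nagel, *Effective bounds for Hodge-theoretic connectivity*, J. Algebraic Geom. 11 (2002).

[No] M. Nori, *Algebraic cycles and Hodge theoretic connectivity*, Invent. Math. 111 (1993).

[O] A. Otwinowska, *Asymptotic bounds for Nori's connectivity theorem*, J. Algebraic Geom. 14 (2005).

[Sa1] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).

[Sa2] M. Saito, *On Kollár's conjecture*, Proc. Sympos. Pure Math. 52, Part 2 (1991).

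[V1] C. Voisin, *Une précision concernant le théorème de Noether*, Math. Ann. 280 (1988).

[V2] C. Voisin, *Une remarque sur l'invariant infinitésimal des fonctions normales*, C. R. Acad. Sci. Paris 307 (1988).

[V3] C. Voisin, *Nori's connectivity theorem and higher Chow groups*, J. Inst. Math. Jussieu 1 (2002).

[V4] C. Voisin, *A geometric application of Nori's connectivity theorem*, Ann. Sc. Norm. Super. Pisa (5) 3 (2004).
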